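\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\phi}{\varphi}

\title{Superexponential divisibility of cycles on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

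\begin{document}
\maketitle

\begin{abstract}
We show that on a very general principally polarised abelian variety of dimension $g$, the least algebraic multiple of the minimal class of dimension $d\le g/2$ is at least $(d/C)^{\lfloor g/2\rfloor}$, for an absolute constant $C$. It therefore grows faster than any exponential in $g$ as soon as $d$ tends to infinity, going beyond the exponential bound of Engel and Schreieder. The proof constructs a topological obstruction to the integral Hodge conjecture which survives arbitrary base change and is multiplicative in products.
\end{abstract}

\tableofcontents

\section{Introduction}

If $(A,\theta)$ is a principally polarised complex abelian variety of dimension $g$, then $\theta^k/k!$ is an indivisible integral Hodge class, the \emph{minimal class} of codimension $k$. When $A$ is very general, every subvariety of codimension $k$ has class an integer multiple of it. We write $m_k(g)$ for the least positive multiple which is the class of an algebraic cycle; intersecting theta divisors shows that $m_k(g)$ divides $k!$.

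The problem of how small the degree of a subvariety can be was studied for curves by Debarre \cite{Deb}. Engel, de Gaay Fortman and Schreieder \cite{EGFS} proved that $m_k(g)$ is even for $g\ge4$ and $2\le k\le g-1$, so that the integral Hodge conjecture fails. More recently, Engel and Schreieder \cite[Theorem 1.1]{ES} proved that for $k<g$ it is divisible by every prime $p\le (k+1)/2$. The divisors found in these papers are squarefree, and they leave the order of growth open within the range
\[
\exp\bigl(k/2+o(k)\bigr)\le m_k(g)\le k!.
\]

\subsection{The growth is superexponential}

Our main result says that each extra dimension of the subvariety brings an extra factor of $p$, for as long as there is room in $A$.

\begin{theorem}\label{thm:main}
Let $0<k<g$, and write $d=g-k$ and $n=\min(k,\lfloor g/2\rfloor)$. For every prime $p$, the integer $m_k(g)$ is divisible by
\begin{equation}
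p^{\min(d,\lfloor n/p\rfloor)}.
\end{equation}
\end{theorem}

For example, the class of any surface in a very general principally polarised abelian variety of dimension $12$ is divisible by $2^2\cdot3^2\cdot5$.

\begin{corollary}\label{cor:growth}
In the notation of Theorem \ref{thm:main} we have
\begin{equation}\label{eq:growth}
\log m_k(g)\ge n\log\min(d,n)-O(n),
\end{equation}
with an absolute implied constant. If $d$ is fixed and $g\to\infty$, then
\begin{equation}\label{eq:harmonic}
\log m_{g-d}(g)\ge\Bigl(1+\frac12+\dots+\frac1d+o(1)\Bigr)\frac g2 .
\end{equation}
\end{corollary}

So $m_k(g)^{1/k}$ tends to infinity whenever both $k$ and $d$ do, however slowly. Moreover, for any fixed $\delta>0$, the corollary and the upper bound $k!$ together determine the order of growth in the range $d\ge g^\delta$:
\[
\log m_k(g)\asymp k\log k\qquad(k\to\infty).
\]

\begin{remark}
We do not determine $m_k(g)$ exactly, and for $d=g^{o(1)}$ we prove no matching upper bound. For $d=1$, Theorem \ref{thm:main} is the theorem of Engel and Schreieder. Our proof does not use their theorem, or the reduction to matroids in \cite{EGFS} on which it rests.
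\end{remark}

\subsection{The obstruction is multiplicative}

Write $\gamma_A\in H_2(A,\ZZ)$ for the minimal curve class. If the classes $\gamma_{A_i}$ each have order divisible by $p$ modulo algebraic classes, there is no formal reason for their exterior product to have order divisible by $p^2$, since a product of varieties contains many cycles besides products of curves. Theorem \ref{thm:main} follows by specialisation from the fact that here these factors of $p$ do accumulate.

\begin{theorem}\label{thm:product}
Let $p$ be a prime, and let $(A_1,\dots,A_e)$ be a very general tuple of principally polarised abelian varieties, each of dimension at least $2p$. Let $Z$ be an effective cycle of dimension $e$ on $A_1\times\dots\times A_e$, whose K\"unneth component in $H_2(A_1)\otimes\dots\otimes H_2(A_e)$ is $c\cdot\gamma_{A_1}\otimes\dots\otimes\gamma_{A_e}$. Then $p^e$ divides $c$.
\end{theorem}

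The exponent cannot be improved in general: a general abelian fourfold is a Prym variety, and a product of $e$ Abel--Prym curves has $c=2^e$.

\subsection{Strategy of proof}

The idea is easiest to see for a single curve of class $c\gamma_A$. Under a maximal degeneration $A$ becomes a real torus $\TT(V)=V_\RR/V$ with a positive definite quadratic form $Q$, and the curve becomes a graph in this torus. Each oriented edge carries a slope in the dual lattice of $V$. Evaluating the slopes on $w\in V$ turns the graph into a $1$-cycle $z(w)$, of homology class $cw$.

Now let $Q$ tend to a semi-definite form with kernel $W\subseteq V$. Every edge whose slope is non-zero on $W$ shrinks to a point in $\TT(V/W)$. For $w\in W$ the moving graph therefore sweeps out a $2$-chain in $\TT(V/W)$ bounding $z(w)$, and flags of subgroups give higher homotopies between these chains. We call the resulting structure a \emph{coherent system}. In Section \ref{sec:coherent} we show that a coherent system in rank at least $2p$ forces $p\mid c$. Coherent systems are the cocycles of a complex of free abelian groups, and from this we deduce that the divisibility is multiplicative.

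The difficulty is that our cycle is only defined on a branched cover of the base of the degeneration, so the graph is a multivalued function of $Q$. Adding up the branches would multiply $c$ by the degree of the cover, and we would learn nothing. In Section \ref{sec:trop} we use Artin vanishing to find integer weights on the branches which sum to $1$ and still fit together to a cycle.

Degenerating along many forms of rank one at once is taken from \cite{EGFS}, and the congruence in Lemma \ref{lem:lefschetz} is the one used in \cite[\S3]{ES}. The idea of obstructing cycles on abelian varieties through their tropical limits is due to Kontsevich, see \cite{Zha}. Complexes of vectors in general position are a standard tool in homological stability, as in \cite{vdK}.

\subsection{Notation and conventions}

We work over $\CC$. For a lattice $L$ we write $\TT(L)=L_\RR/L$, so that $H_j(\TT(L))=\Lambda^jL$. We write $C_*$ for normalised singular chains; when forming total complexes we put $C_j$ in cohomological degree $-j$. The symbol $\pm$ denotes a sign which depends only on the dimensions involved.

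\section{Coherent systems on real tori}\label{sec:coherent}

This section is purely topological.

\subsection{The complex of coherent systems}

Let $V$ be a lattice of rank $h$, and $\cP$ a finite set of non-zero saturated subgroups of $V$. A \emph{flag} is a possibly empty chain $\phi=(W_1\subsetneq\dots\subsetneq W_r)$ in $\cP$. We set $|\phi|=r$, $\phi^-=W_1$ and $\phi^+=W_r$, with the convention that $\emptyset^-=V$ and $\emptyset^+=0$. The flags form the basis of a chain complex, with
\[
\partial\phi=\sum_{j=1}^r(-1)^{j-1}(\phi\smallsetminus W_j).
\]

\begin{definition}
We define a complex $E=E(V,\cP)$ by
\begin{equation}
E^q=\prod_\phi\Hom\bigl(\phi^-,\,C_{|\phi|+1-q}(\TT(V/\phi^+))\bigr),\qquad (dz)_\phi=\partial z_\phi-(-1)^qz_{\partial\phi}.
\end{equation}
Here each term of $z_{\partial\phi}$ is restricted to $\phi^-$ and pushed forward to $\TT(V/\phi^+)$. A \emph{coherent system} is a cocycle $z\in E^0$. Its \emph{class} is the endomorphism $w\mapsto[z_\emptyset(w)]$ of $V=H_1(\TT(V))$.
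\end{definition}

\begin{theorem}\label{thm:coherent}
Suppose $h\ge2p$. Then there is a finite set $\cP$ such that the class of every coherent system lies in $p\ZZ\cdot\id_V$.
\end{theorem}

The proof occupies the next three subsections. In them we assume $h\ge 2p$, write $T=\TT(V)$, and take chains and cohomology with coefficients in $\FF_p$.

\subsection{Simplices in general position}

Let $\tilde V=V\oplus\ZZ$ and $\tilde V_p=\tilde V\otimes\FF_p$, and let $v\in V$ act on $\tilde V$ by $(x,t)\mapsto(x+tv,t)$.

\begin{definition}
We write $K$ for the simplicial complex with vertex set $V\times\{1\}$, whose simplices are the sets of vertices which are linearly independent in $\tilde V_p$. Its $j$-skeleton is $K^j$. For a simplex $\sigma$ we write $\langle\sigma\rangle\subseteq\tilde V_p$ for its span, and $W_\sigma\subseteq V$ for the saturation of the group generated by the differences of its vertices.
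\end{definition}

The group $V$ acts freely on the set of non-empty simplices. The independence complex of a finite matroid of rank $r$ is shellable, hence $(r-2)$-connected \cite[\S7.3]{Bjo}. Passing to unions, we find that $K$ is $(h-1)$-connected, and that the link of a simplex with $b$ vertices is $(h-b-1)$-connected. The inclusion of the vertices extends to an equivariant map
\[
x\colon K\to V_\RR\times\{1\}\subseteq\tilde V_\RR,
\]
affine on each simplex. The induced map
\begin{equation}\label{eq:skeleton}
H^j(T)\to H^j(K^p/V)
\end{equation}
is then bijective for $j<p$ and injective for $j=p$.

A \emph{coefficient system} $G$ assigns a vector space (or a complex of vector spaces) $G(\sigma)$ to each non-empty simplex, covariantly for inclusions and equivariantly for $V$. If $K'\subseteq K$ is a $V$-stable subcomplex, an $m$-cochain on $K'$ is an equivariant function sending each chain $\sigma_0\subsetneq\dots\subsetneq\sigma_m$ in $K'$ to an element of $G(\sigma_m)$. These are cochains on the barycentric subdivision, with the usual coboundary $\delta$, and we write $H^*_V(K';G)$ for the cohomology of the total complex. For a system of vector spaces, an orbit of $q$-simplices contributes to relative cohomology only in degree $q$. Hence restriction from $K$ to $K^{p+1}$ is an isomorphism in degrees at most $p$.

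\begin{lemma}\label{lem:vanishing}
Let $I_j(\sigma)$ be the kernel of $\Lambda^j\tilde V_p\to\Lambda^j(\tilde V_p/\langle\sigma\rangle)$. Then $H^j_V(K;I_j)=0$ for $0\le j\le p$.
\end{lemma}

\begin{proof}
Writing $\Gamma^a$ for divided powers, we have the Koszul resolution
\[
0\to\Gamma^j\langle\sigma\rangle\to\Gamma^{j-1}\langle\sigma\rangle\otimes\tilde V_p\to\dots\to\langle\sigma\rangle\otimes\Lambda^{j-1}\tilde V_p\to I_j(\sigma)\to0,
\]
which is exact in every characteristic. So it suffices to show, for $1\le a\le j$, that the system $\Gamma^a\langle\sigma\rangle\otimes\Lambda^{j-a}\tilde V_p$ has no cohomology in degree $j+a-1$. This degree is at most $2p-1$, and so is less than $h$.

The space $\Gamma^a\langle\sigma\rangle$ has a basis of divided power monomials in the vertices of $\sigma$. A monomial with support $\tau$ occurs exactly when $\tau\subseteq\sigma$, and $V$ permutes the monomials freely. The cochain complex is therefore a product, over orbits of monomials, of the ordinary cochain complexes of $K$ relative to the complement of the open star of $\tau$, with constant coefficients. The cohomology of such a complex in degree $m$ is the reduced cohomology of the link of $\tau$ in degree $m-\#\tau$, which vanishes for $m<h$.
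\end{proof}

Let $\tilde T=\TT(\tilde V)$. It carries an action of $V$ which is trivial on $T\subseteq\tilde T$. If $(v,1)$ is a vertex of $\sigma$, then $(x,t)\mapsto x-tv$ defines a surjection $\tilde V\to V/W_\sigma$ which does not depend on the choice of vertex. Modulo $p$ its kernel contains $\langle\sigma\rangle$, and equals it for dimension reasons. Setting $G(\sigma)=C_*(\TT(V/W_\sigma))$, we obtain maps of coefficient systems
\[
C_*(T)\to C_*(\tilde T)\to G.
\]

\begin{lemma}\label{lem:restrict}
If a class in $H^0_V(K^{p+1};C_*(\tilde T))$ maps to zero in $H^0_V(K^{p+1};G)$, then its restriction to $K^p$ is zero.
\end{lemma}

\begin{proof}
The class lifts to $H^0_V(K^{p+1};I)$, where $I$ is the mapping fibre of $C_*(\tilde T)\to G$. The $j$th homology of $I$ is $I_j$. Filtering by the dimension of simplices in the barycentric subdivision, the $j$th graded piece of $H^0_V(K^{p+1};I)$ is a subquotient of $H^j_V(K^{p+1};I_j)$. This vanishes for $j\le p$ by Lemma \ref{lem:vanishing}. So the lift is represented by a cochain supported on simplices of dimension $p+1$, and there are none of these in $K^p$.
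\end{proof}

\subsection{The connecting homomorphism}

The cup and Pontryagin products make $\bigoplus_jH^j(T)\otimes H_j(T)$ into a commutative graded ring; it is the ring of graded endomorphisms of $H_*(T)$ under convolution. Choose a basis of $V$, and let $\zeta_i\in H^1(T)\otimes H_1(T)$ be the projection onto the $i$th basis vector. Then $\zeta_i^2=0$, and the identity map of $T$ has class
\[
\prod_{i=1}^h(1+\zeta_i)=1+\zeta+\zeta^{[2]}+\dots+\zeta^{[h]},
\]
where $\zeta^{[j]}$ is the $j$th elementary symmetric function of the $\zeta_i$. For $j<p$ we have $\zeta^{[j]}=\zeta^j/j!$.

\begin{lemma}\label{lem:lefschetz}
The element $\zeta^{[p]}$ does not lie in $\zeta\cdot\bigl(H^{p-1}(T)\otimes H_{p-1}(T)\bigr)$.
\end{lemma}

\begin{proof}
Up to sign, the products $\zeta_J=\prod_{i\in J}\zeta_i$ are part of the monomial basis of our ring. Consider the linear form which adds up the coefficients of the $\zeta_J$ with $J\subseteq\{1,\dots,2p-1\}$ and $\#J=p$. On $\zeta^{[p]}$ it takes the value $\binom{2p-1}{p}\equiv1\pmod p$. On $\zeta\cdot\zeta_{J'}$, with $J'\subseteq\{1,\dots,2p-1\}$ of size $p-1$, it takes the value $p\equiv0$. On the product of $\zeta$ with any other monomial it vanishes.
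\end{proof}

We also write $\zeta$ for its pullback to
\[
H^0_V(K^p;C_*(T))=\bigoplus_jH^j(K^p/V)\otimes H_j(T).
\]

\begin{lemma}\label{lem:wang}
The image of $\zeta$ in $H^0_V(K^p;C_*(\tilde T))$ is non-zero.
\end{lemma}

\begin{proof}
Let $\mathcal A\subseteq\tilde{\mathcal A}$ be the cochain complexes of $K^p$ with coefficients in $C_*(T)$ and in $C_*(\tilde T)$. Since $V$ acts by group automorphisms, these are differential graded algebras under the cup and Pontryagin products. Let $\xi\in\mathcal A$ be the cocycle given by the map $K^p/V\to T$. The formula $(\kappa,t)\mapsto t\cdot x(\kappa)$, for $\kappa\in K^p$ and $0\le t\le1$, defines an equivariant homotopy in $\tilde T$ from the zero map to this map. It gives an element $\chi\in\tilde{\mathcal A}$ with $d\chi=\xi-1$.

Multiplication by $\chi$ is thus a chain map $\mathcal A[1]\to\tilde{\mathcal A}/\mathcal A$, and we claim that it is a quasi-isomorphism. Filter by the dimension of simplices. On graded pieces the map is, simplex by simplex, the Pontryagin product with a path which starts and ends in $T$ and winds once around the circle $\tilde T/T$. Such a product induces isomorphisms $H_j(T)\to H_{j+1}(\tilde T,T)$, proving the claim. From the long exact sequence we deduce that the kernel of $H^0(\mathcal A)\to H^0(\tilde{\mathcal A})$ is $(\xi-1)H^0(\mathcal A)$.

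Suppose then that
\[
\zeta=(\zeta+\zeta^{[2]}+\cdots)(f_0+f_1+\cdots),\qquad f_j\in H^j(K^p/V)\otimes H_j(T).
\]
In degree $1$ this gives $f_0=1$. In degree $p$ it gives
\[
\zeta^{[p]}=-\sum_{j=1}^{p-1}\frac{\zeta^j}{j!}f_{p-j}.
\]
By \eqref{eq:skeleton} the classes $f_1,\dots,f_{p-1}$ come from $T$, and this equality already holds in $H^p(T)\otimes H_p(T)$. This contradicts Lemma \ref{lem:lefschetz}.
\end{proof}

\subsection{Divisibility of coherent systems}

\begin{proof}[Proof of Theorem \ref{thm:coherent}]
By Lemmas \ref{lem:restrict} and \ref{lem:wang}, the image of $\zeta$ in $H^0_V(K^{p+1};G)$ is non-zero. Write $K^{p+1}$ as a countable increasing union of $V$-stable subcomplexes $K'$ with finitely many orbits of simplices. The groups $H^q_V(K';G)$ are finite, so there is no $\varprojlim^1$ term and $H^0_V(K^{p+1};G)=\varprojlim H^0_V(K';G)$. We may therefore fix one $K'$ such that the image of $\zeta$ in $H^0_V(K';G)$ is non-zero.

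Let $\cP$ consist of the groups $W_\sigma$ for $\sigma\in K'$ of positive dimension, together with the lines spanned by the vectors of a basis of $V$ and by their sum. Let $z$ be a coherent system. For $W\in\cP$ the equation $\partial z_{(W)}=z_\emptyset$ shows that the class of $z$ preserves $W$. By our choice of lines the class is $c\cdot\id_V$ for some $c\in\ZZ$.

Choose a vertex $v(\sigma)$ of each simplex, equivariantly, and put
\[
u(\sigma_0,\sigma_1)=v(\sigma_1)-v(\sigma_0)\in W_{\sigma_1}.
\]
This is a $V$-valued $1$-cocycle classifying the cover $K'\to K'/V$. Hence $z_\emptyset\circ u$, reduced modulo $p$, represents $c\zeta\in H^0_V(K';C_*(T))$. Define a cochain $y$ with values in $G$ by $y(\sigma_0)=0$ and
\[
y(\sigma_0,\dots,\sigma_m)=z_{(W_{\sigma_1},\dots,W_{\sigma_m})}\bigl(u(\sigma_0,\sigma_1)\bigr)\qquad(m\ge1).
\]
The equations $\partial z_\phi=z_{\partial\phi}$ and $u(\sigma_0,\sigma_2)-u(\sigma_1,\sigma_2)=u(\sigma_0,\sigma_1)$ give $\partial y+\delta y=0$ on chains with $m\ge2$, and $\partial y+\delta y=z_\emptyset\circ u$ on chains with $m=1$. So $c\zeta$ maps to zero in $H^0_V(K';G)$, and $p$ divides $c$.
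\end{proof}

\subsection{Products}

We return to integer coefficients. Let $V_1,\dots,V_e$ be lattices of rank at least $2p$, with sets $\cP_i$ as in Theorem \ref{thm:coherent}, and put $V=\bigoplus V_i$. A \emph{multiflag} $\phi=(\phi_1,\dots,\phi_e)$ consists of a flag in each $\cP_i$. We set $|\phi|=\sum|\phi_i|$ and $\phi^+=\bigoplus\phi_i^+$, and we form $\partial\phi$ in the tensor product of the complexes of flags.

\begin{definition}
An \emph{$e$-fold coherent system} is a collection of homomorphisms
\[
z_\phi\colon\phi_1^-\otimes\dots\otimes\phi_e^-\to C_{e+|\phi|}(\TT(V/\phi^+))
\]
with $\partial z_\phi=z_{\partial\phi}$. Its \emph{class} is the endomorphism of $V_1\otimes\dots\otimes V_e$ sending $w$ to the K\"unneth component of $[z_\emptyset(w)]$ in $\bigotimes H_1(\TT(V_i))$.
\end{definition}

\begin{lemma}\label{lem:tensor}
The class of an $e$-fold coherent system lies in $p^e\ZZ\cdot\id$.
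\end{lemma}

\begin{proof}
Put $E_i=E(V_i,\cP_i)$. Choosing a $V_i$-valued $1$-cocycle on $\TT(V_i)$ which induces the identity on $H_1$, we extend the class to a chain map $\varepsilon_i\colon E_i\to\End(V_i)$, the target being placed in degree $0$. The Alexander--Whitney map is natural. After adjusting by signs depending only on the multidegree, it therefore turns an $e$-fold coherent system into a $0$-cocycle of $\bigotimes E_i$. The image of this cocycle under $\bigotimes\varepsilon_i$ is the class of the system, up to sign.

Since $\End(V_i)$ is torsion-free, $\varepsilon_i$ factors through the quotient complex
\[
\bar E_i=\bigl[E_i^0/B_i\to E_i^1\to E_i^2\to\cdots\bigr],
\]
where $B_i$ is the saturation of the group of coboundaries. All terms of $\bar E_i$ are torsion-free, hence flat. As $E_i^1$ is free we can write $\bar E_i^0=H_i\oplus H_i'$, where $H_i$ is the group of cocycles and $d$ is injective on $H_i'$. There are no terms of negative degree, so by flatness the $0$-cocycles of $\bigotimes\bar E_i$ are exactly $\bigotimes H_i$. Finally, $\varepsilon_i(H_i)\subseteq p\ZZ\cdot\id$ by Theorem \ref{thm:coherent}.
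\end{proof}

\section{Tropicalising a multivalued cycle}\label{sec:trop}

We keep the lattices $V_i$ and the sets $\cP_i$, and write $U=\bigoplus U_i$ for the dual of $V$. In this section we construct an $e$-fold coherent system from a family of algebraic cycles.

\subsection{The degeneration}

For each $i$ choose finitely many non-zero vectors $\alpha_s\in U_i$, indexed by $s\in S_i$, such that for every $W\in\cP_i\cup\{0\}$ those $\alpha_s$ which vanish on $W$ span the annihilator of $W$ over $\QQ$. Let $S=\bigsqcup S_i$ and $l=\#S$. For $y\in\RR_{\ge0}^S$ define
\[
Q(y)\colon V_\RR\to U_\RR,\qquad v\mapsto\sum_sy_s\alpha_s(v)\alpha_s.
\]
The image of $Q(y)$ is spanned by the $\alpha_s$ with $y_s>0$. In particular $Q(y)$ is invertible if all $y_s$ are positive (we write $y>0$), and
\[
\mathcal D=\{(y,a)\in\RR_{\ge0}^S\times U_\RR : a\in Q(y)V_\RR\}
\]
is a convex cone.

Let $\Delta\subseteq\CC^S$ be a small polydisc with coordinates $t_s$. For any space over $\Delta$, a superscript $\circ$ denotes the locus where all $t_s$ are non-zero. Let $v\in V$ act on $(U\otimes\CC^*)\times\Delta^\circ$ through multiplication by $\prod_s(\alpha_s\otimes t_s)^{\alpha_s(v)}$. The quotient $X^\circ\to\Delta^\circ$ is a family of products $A_1\times\dots\times A_e$ of principally polarised abelian varieties, with $\dim A_i=\operatorname{rk}V_i$. It has a continuous map
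\begin{equation}\label{eq:betti}
\beta\colon X^\circ\to\TT(V),\qquad(z,t)\mapsto Q(-\log|t|)^{-1}(-\log|z|).
\end{equation}
Through $\beta$, an element $\eta\in U_i$ defines a class in $H^1(A_i)$. If $\tilde w\in H^1(A_i)$ restricts to $w\in V_i=H^1(U_i\otimes\CC^*)$, then
\begin{equation}\label{eq:pairing}
\langle\gamma_{A_i},\eta\cup\tilde w\rangle=\pm\eta(w).
\end{equation}

We use Mumford's construction \cite{Mum} in its analytic form, for which see \cite{survey}, applied to convex piecewise-linear functions bending along the hyperplanes $\alpha_s\in\ZZ$. It provides a $V$-invariant fan supported on $\mathcal D$ with the following properties: $V$ acts freely and properly discontinuously on the preimage $\tilde X$ of $\Delta$ in the associated toric variety, and $X=\tilde X/V$ is an extension of $X^\circ$ which is projective over $\Delta$.

For the rest of this section we fix $c\in\ZZ$ and make the following assumption:
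\begin{itemize}
\item[$(*)$] every fibre of $X^\circ\to\Delta^\circ$ carries an effective $e$-cycle whose K\"unneth component in $\bigotimes H_2(A_i)$ is $c\cdot\gamma_{A_1}\otimes\dots\otimes\gamma_{A_e}$.
\end{itemize}
The relative Chow space of $X/\Delta$ has countably many components, each projective over $\Delta$, and the condition in $(*)$ is invariant under deformation. So some component parametrising such cycles surjects onto $\Delta$. We cut it by general hyperplanes, and resolve the singularities of the result and of the components of the universal cycle, repeating each component according to its multiplicity. After shrinking $\Delta$ this gives proper maps of complex manifolds
\[
Z\to Y\xrightarrow{\ \pi\ }\Delta
\]
and a map $Z\to X$ over $\Delta$, such that:
\begin{enumerate}
\item $Y$ is connected and $\pi$ is surjective and generically finite;
\item $Z$ has pure dimension $N=l+e$, and its general fibre over $Y$ pushes forward to a cycle as in $(*)$;
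\item $Y\smallsetminus Y^\circ$ and $Z\smallsetminus Z^\circ$ are strict normal crossings divisors.
\end{enumerate}
We may assume that all of these extend over a neighbourhood of the closure of $\Delta$.

\subsection{A substitute for a section}

The group $H_l(\Delta^\circ,\ZZ)\cong\ZZ$ is generated by the class $\tau$ of a torus on which all $|t_s|$ are constant. Poincar\'e duality identifies $H_l$ with $H^l_c$, so proper pullback defines a class $\pi^!\tau\in H_l(Y^\circ,\ZZ)$. Pushing it forward again multiplies $\tau$ by the degree of $\pi$. The next lemma gives a way back which avoids this factor.

\begin{lemma}\label{lem:lambda}
There is a homomorphism $\lambda\colon H_l(Y^\circ,\ZZ)\to\ZZ$ with $\lambda(\pi^!\tau)=1$.
\end{lemma}

\begin{proof}
Let $j\colon\Omega\to\Delta^\circ$ be the complement of a hypersurface, such that $\pi$ is a finite covering over $\Omega$. Put $\cF=Rj_*(\pi_*\ZZ|_\Omega)$. The natural map $\ZZ\to\cF$ factors through $R\pi_*\ZZ$, giving maps
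\[
H^l_c(\Delta^\circ,\ZZ)\to H^l_c(Y^\circ,\ZZ)\to H^l_c(\Delta^\circ,\cF).
\]
The last group is finitely generated, because our data extend beyond the closure of $\Delta$. It suffices to show that it is torsion-free, and that the image of $\tau$ is not divisible by any prime $\ell$.

Write $\cF_\ell=\cF\otimes^L\FF_\ell$. Since $\Omega$ is the complement of a hypersurface, $\cF_\ell[l]$ is perverse. The perverse sheaf $\FF_\ell[l]$ is simple, so the non-zero map $\FF_\ell[l]\to\cF_\ell[l]$ is injective and its cone is perverse. On a Stein manifold a perverse sheaf has no compactly supported cohomology in negative degrees \cite[Theorem 10.3.8]{KS}. Applied to $\cF_\ell[l]$ this shows that $H^l_c(\Delta^\circ,\cF)$ has no $\ell$-torsion. Applied to the cone it shows that $\tau$ has non-zero image in $H^l_c(\Delta^\circ,\cF_\ell)$.
\end{proof}

We fix such a $\lambda$.

\subsection{Weighted cones}

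Near a point of $Z$ over $0\in\Delta$, choose coordinates in which the boundary is $x_1\cdots x_b=0$, and lift the map $Z\to X$ to $\tilde X$. Characters of the torus pull back to monomials times units, so the lift $(z,t)$ satisfies
\begin{equation}\label{eq:local}
-\log|t|=\mu(r)+(\text{pluriharmonic}),\qquad-\log|z|=a(r)+(\text{pluriharmonic}).
\end{equation}
Here $r=(-\log|x_j|)_{j\le b}$, the maps $\mu\colon\RR^b\to\RR^S$ and $a\colon\RR^b\to U_\RR$ are linear and integral, and the pluriharmonic terms extend across the boundary. The map $(\mu,a)$ sends each basis vector into a cone of the fan, hence sends $\RR^b_{\ge0}$ into $\mathcal D$. No basis vector is killed by $\mu$, so $\mu$ is proper on $\RR_{\ge0}^b$. Changing the lift by $v\in V$ replaces $a(r)$ by $a(r)+Q(\mu(r))v$.

A \emph{corner} is a point $P\in Z$ over $0$ with $b=N$; there are finitely many. We write $\mu_P$ and $a_P$ for the above maps, and $T_P\subseteq Z^\circ$ for a small torus $|x_1|=\dots=|x_N|=\epsilon$. The ordering of the coordinates orients both $T_P$ and $\RR^N$.

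\begin{definition}
Push $[T_P]$ forward to $Y^\circ\times(U\otimes\CC^*)$, take its K\"unneth component in $H_l(Y^\circ)\otimes\Lambda^eU$, and apply $\lambda$. The result is the \emph{weight} $\omega_P\in\Lambda^eU$.
\end{definition}

\begin{lemma}\label{lem:vertical}
The weight $\omega_P$ lies in $\Lambda^e\bigl(a_P(\ker\mu_P)\bigr)$, and is independent of the lift.
\end{lemma}

\begin{proof}
The map $T_P\to Y^\circ$ factors through a punctured coordinate polydisc, which is homotopy equivalent to a torus of dimension $l'\le l$. Let $\psi\colon\RR^N\to\RR^{l'}$ be the induced map on $H_1$; then $\ker\psi\subseteq\ker\mu_P$. If $\psi$ has rank less than $l$ then $\omega_P=0$. Otherwise $\ker\psi$ has dimension $e$. Computing in a basis of $\RR^N$ which extends a basis $k_1,\dots,k_e$ of $\ker\psi$, we find that $\omega_P$ is $a_P(k_1)\wedge\dots\wedge a_P(k_e)$ times a number independent of the lift. The restriction of $a_P$ to $\ker\mu_P$ is also independent of the lift.
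\end{proof}

Suppose a facet of the cone $\RR^N_{\ge0}$ of a corner contains a point $r$ with $\mu(r)>0$. Then every $t_s$ vanishes on one of the corresponding $N-1$ boundary divisors. The connected component $R$ of their intersection through the corner is thus a smooth compact curve lying over $0$.

\begin{lemma}\label{lem:balancing}
At each corner $P\in R$, order the coordinates so that the $N-1$ divisors containing $R$ come first, in a fixed order. Then the lifts can be chosen so that the maps $(\mu_P,a_P)$ all agree on $\RR^{N-1}$, and
\[
\sum_{P\in R}\omega_P=0.
\]
\end{lemma}

\begin{proof}
Remove from $R$ small open discs around its corners. A tubular neighbourhood provides a principal $(S^1)^{N-1}$-bundle $M\subseteq Z^\circ$ over the remaining surface, with oriented boundary homotopic to $\pm\sum_PT_P$. Continuing a lift of $M\to X^\circ$ around a loop changes it by some $v\in V$. The classes in $U=H_1(U\otimes\CC^*)$ of the $N-1$ fibre circles stay constant during the continuation, so $Q(\mu(r))v=0$ for all $r\in\RR^{N-1}_{\ge0}$. Choosing $r$ with $\mu(r)>0$ gives $v=0$.

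Hence the lift exists on all of $M$, which proves the first claim. It also shows that $\sum_P[T_P]$ is a boundary in $Y^\circ\times(U\otimes\CC^*)$, which proves the second.
\end{proof}

\subsection{Slicing the cones}

For $W\in\cP_i$ let $b_W\in\RR^{S_i}$ be the indicator vector of $\{s:\alpha_s(W)=0\}$, and choose $b=(b_1,\dots,b_e)\in\RR^S$ with $b>0$. For a multiflag $\phi$, let $B_\phi$ be the product over $i$ of the simplices with ordered vertex sets $\{*\}\cup\phi_i$. Sending $*$ to $b_i$ and $W$ to $b_W$ in the $i$th factor defines an affine map
\[
y\colon B_\phi\to\RR^S_{\ge0}.
\]
Write $\xi_{i,*}$ for the barycentric coordinate of $*$ in the $i$th factor, and $B_\phi'$ for the locus where all the $\xi_{i,*}$ are positive. On $B_\phi'$ we have $y>0$.

\begin{definition}
For a corner $P$, the \emph{slice} $\Pi_{P,\phi}$ is the closure in $B_\phi\times\RR^N_{\ge0}$ of
\[
\{(\xi,r)\in B_\phi'\times\RR^N_{\ge0}:y(\xi)=\mu_P(r)\}.
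\]
\end{definition}

For $\xi\in B'_\phi$ the map $b\mapsto y(\xi)$ is a submersion. So for general $b$ the equation $y(\xi)=\mu_P(r)$ is transverse on every face of $B'_\phi\times\RR^N_{\ge0}$, for all $P$ and $\phi$; we take $b$ general from now on. Each slice is then empty or a compact oriented polytope of dimension $e+|\phi|$. Its barycentric subdivision gives a singular chain $[\Pi_{P,\phi}]$, whose boundary is the sum of the chains of its oriented facets.

\begin{lemma}\label{lem:continuous}
The formula $(\xi,r)\mapsto Q(y(\xi))^{-1}a_P(r)$ extends to a continuous map
\[
\beta_{P,\phi}\colon\Pi_{P,\phi}\to\TT(V/\phi^+),
\]
independent of the lift.
\end{lemma}

\begin{proof}
Write the image under $(\mu_P,a_P)$ of the $j$th basis vector as $(\mu_j,Q(\mu_j)v_j)$ with $v_j\in V_\RR$. If $\mu_P(r)>0$, the solution of $Q(\mu_P(r))v=a_P(r)$ is the vector minimising
\[
\sum_{j,s}r_j\,\mu_{j,s}\,\alpha_s(v-v_j)^2.
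\]
By Cramer's rule and the Cauchy--Binet formula, it is a convex combination of the solutions of the non-singular square subsystems of the equations $\alpha_s(v-v_j)=0$. In particular it is bounded independently of $r$.

The closure of the graph of our formula in $\Pi_{P,\phi}\times V_\RR$ is therefore compact, and its points satisfy $Q(y(\xi))v=a_P(r)$. By the choice of the $\alpha_s$, the kernel of $Q(y(\xi))$ is contained in $\phi^+_\RR$ for every $\xi\in B_\phi$. So modulo $\phi_\RR^+$ this closure is the graph of a map, which is continuous by compactness. A change of lift translates it by an element of $V$.
\end{proof}

For $w_i\in\phi_i^-$ we now set
\begin{equation}\label{eq:system}
z_\phi(w_1\otimes\dots\otimes w_e)=\sum_P\omega_P(w_1\wedge\dots\wedge w_e)\cdot(\beta_{P,\phi})_*[\Pi_{P,\phi}].
\end{equation}
Reordering the coordinates at $P$ changes both factors by the same sign, so this is well defined.

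\begin{lemma}\label{lem:system}
After multiplication by signs depending only on $|\phi|$, the $z_\phi$ form an $e$-fold coherent system.
\end{lemma}

\begin{proof}
The facets of the slices are of three kinds.
\begin{enumerate}
\item Slices for the multiflags obtained by deleting one subgroup from $\phi$. These contribute $\pm z_{\partial\phi}$ to $\partial z_\phi$.
\item Slices of facets of $\RR^N_{\ge0}$. Such a facet contains a point with $\mu_P(r)>0$, so these contributions cancel by Lemma \ref{lem:balancing}.
\item Facets $F$ on which some $\xi_{i,*}$ vanishes.
\end{enumerate}
It remains to see that a facet of the third kind has coefficient zero. By transversality, the affine span of $\Pi_{P,\phi}$ is the whole solution space of $y(\xi)=\mu_P(r)$. The span of $F$ is cut out inside it by $\xi_{i,*}=0$. Hence the directions of $F$ include $\{0\}\times\ker\mu_P$.

On $F$ the $i$th component of $y(\xi)$ is a combination of vectors $b_W$ with $W\supseteq\phi_i^-$, so $w_i$ annihilates the image of $Q(y(\xi))$. Since $(\mu_P,a_P)$ maps the cone into $\mathcal D$, the linear function $w_i\circ a_P$ vanishes on $F$, and therefore on $\ker\mu_P$. Lemma \ref{lem:vertical} now gives $\omega_P(w_1\wedge\dots\wedge w_e)=0$.
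\end{proof}

\subsection{The class of the system}

So far we have only used that $\lambda$ is a homomorphism. Its normalisation enters here.

\begin{lemma}\label{lem:class}
The class of the system \eqref{eq:system} is $\pm c\cdot\id$.
\end{lemma}

\begin{proof}
Take $w_i\in V_i$ and $\eta_i\in U_i$. Put $w=w_1\wedge\dots\wedge w_e$, and view $\eta=(\eta_1,\dots,\eta_e)$ as a map $\TT(V)\to(\RR/\ZZ)^e$. We must show that the degree of $\eta$ on $z_\emptyset(w_1\otimes\dots\otimes w_e)$ is $\pm c\prod\eta_i(w_i)$. In a chart as in \eqref{eq:local}, consider the linear map
\[
\Phi=(\mu,\ \eta\circ Q(b)^{-1}\circ a)
\]
with values in $\RR^S\times\RR^e=\RR^N$. Counting preimages of a general $\rho\in(\RR/\ZZ)^e$, the degree in question is
\begin{equation}\label{eq:degree}
\pm\sum_{(P,r)}\operatorname{sign}(\det\Phi_P)\,\omega_P(w),
\end{equation}
summed over corners $P$ and points $r\in\RR^N_{>0}$ with $\Phi_P(r)\in\{b\}\times(\rho+\ZZ^e)$.

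We compute the same sum on $Z$. For $L\gg0$ let
\[
Z_L=\{-\log|t|=Lb,\ \eta\circ\beta=\rho\}\subseteq Z^\circ,\qquad Y_L=\{-\log|t|=Lb\}\subseteq Y^\circ .
\]
Cover the fibre of $Z$ over $0$ by finitely many charts on which the pluriharmonic terms in \eqref{eq:local} are bounded; by properness they cover $Z_L$. At a point of $Z_L$ the vector $r/L$ is bounded, and by \eqref{eq:betti} its image under $\Phi$ is within $O(1/L)$ of $\{b\}\times(\rho+\ZZ^e)$. As $b$ and $\rho$ are general, this set misses the image of every face of an orthant on which $\Phi$ has rank less than $N$. So the chart is that of a corner $P$, the map $\Phi_P$ is invertible, and $r/L$ is close to one of the points in \eqref{eq:degree}.

Since $\Phi_P$ is invertible, we can multiply the $x_j$ by units so as to remove the pluriharmonic terms from the $N$ equations of $Z_L$. These equations then prescribe the $|x_j|$. Thus $Z_L$ is cut out transversally, and is a disjoint union of tori $T_{P,r}$, one for each term of \eqref{eq:degree}. Oriented as a preimage, $T_{P,r}$ is homotopic to $\pm\operatorname{sign}(\det\Phi_P)\,T_P$. In the new coordinates each $t_s$ is a constant times a monomial, so $T_{P,r}$ submerses onto the torus $\{-\log|t|=Lb\}$ in $\Delta^\circ$.

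The same argument on $Y$ shows that $\pi$ is a local isomorphism along $Y_L$. So the components $Y'$ of $Y_L$ are tori covering that torus, and with the induced orientations $\sum[Y']=\pi^!\tau$. Each $T_{P,r}$ is a fibre bundle over one of the $Y'$, say with oriented fibre $F_{P,r}$. By the definition of the weight,
\[
\operatorname{sign}(\det\Phi_P)\,\omega_P(w)=\pm\lambda([Y'])\cdot\langle[F_{P,r}],w\rangle .
\]
Now fix $Y'$. It is totally real of maximal dimension, so it lies in no proper analytic subset of $Y$, and we can choose $q\in Y'$ for which the fibre $Z_q$ is smooth and gives a cycle as in $(*)$. The fibres $F_{P,r}$ over $q$ together make up the transverse preimage of $\rho$ in $Z_q$. Using \eqref{eq:pairing}, we get
\[
\sum_{T_{P,r}\to Y'}\langle[F_{P,r}],w\rangle=\pm\langle[Z_q],\eta_1\cup\tilde w_1\cup\dots\cup\eta_e\cup\tilde w_e\rangle=\pm c\prod_i\eta_i(w_i).
\]
This does not depend on $Y'$, and $\sum\lambda([Y'])=\lambda(\pi^!\tau)=1$. Summing over $Y'$ completes the proof.
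\end{proof}

Combining Lemmas \ref{lem:tensor}, \ref{lem:system} and \ref{lem:class} yields

\begin{corollary}\label{cor:key}
Assumption $(*)$ implies that $p^e$ divides $c$.
\end{corollary}

\section{Cycles on very general abelian varieties}

We use the standard specialisation argument. The relative Chow space of a polarised family has countably many components, each proper over the base. So an effective cycle on a very general fibre specialises to an effective cycle on every fibre, whose class is obtained by parallel transport.

\subsection{On products}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Take $V_i$ of rank $\dim A_i$. The class $\gamma_{A_1}\otimes\dots\otimes\gamma_{A_e}$ is invariant under monodromy, so specialising $Z$ shows that $(*)$ holds. Now apply Corollary \ref{cor:key}.
\end{proof}

\subsection{On a single abelian variety}

\begin{proof}[Proof of Theorem \ref{thm:main}]
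Let $e=\min(d,\lfloor n/p\rfloor)$, which we may assume positive; then $e\le d$, $pe\le k$ and $2pe\le g$. It is enough to show that $p^e\mid m$ whenever $m\theta^k/k!$ is the class of a subvariety of a very general $A$. By specialisation this class is effective on every product
\[
A_1\times\dots\times A_e\times E_1\times\dots\times E_{g-2pe},
\]
where the $(A_i,\theta_i)$ are principally polarised of dimension $2p$ and the $E_i$ are elliptic curves.

The inequalities $e\le d$ and $pe\le k$ say that $0\le d-e\le(g-2pe)+e(p-1)$. We can therefore write
\[
d-e=j_0+j_1+\dots+j_e,\qquad 0\le j_0\le g-2pe,\qquad 0\le j_1,\dots,j_e\le p-1.
\]
Intersect our cycle with general fibres of the projections to $E_1,\dots,E_{j_0}$, and with the preimages of $j_i$ general translates of a theta divisor of $A_i$ for each $i$. Pushing forward gives an effective $e$-cycle on $A_1\times\dots\times A_e$.

The minimal class of a product is the sum of the exterior products of the minimal classes of its factors, and on $A_i$ we have
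\[
\theta_i^{\,j}\cdot\frac{\theta_i^{\,2p-1-j}}{(2p-1-j)!}=\frac{(2p-1)!}{(2p-1-j)!}\,\gamma_{A_i}.
\]
Hence $(*)$ holds with
\[
c=m\prod_{i=1}^e\frac{(2p-1)!}{(2p-1-j_i)!}.
\]
Since $j_i\le p-1$, each of these fractions is a product of integers strictly between $p$ and $2p$, and so is prime to $p$. By Corollary \ref{cor:key} we conclude that $p^e\mid m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Write $\vartheta(x)=\sum_{p\le x}\log p$. By Theorem \ref{thm:main},
\[
\log m_k(g)\ge\sum_p\min(d,\lfloor n/p\rfloor)\log p=\sum_{j=1}^d\vartheta(n/j).
\]
For fixed $d$ and large $g$ we have $n=\lfloor g/2\rfloor$, so \eqref{eq:harmonic} follows from the prime number theorem. In general put $d'=\min(d,n)$. Keeping only the primes $p>n/d'$, the sum is at least
\[
n\sum_{n/d'<p\le n}\frac{\log p}{p}-\vartheta(n)=n\log d'+O(n)
\]
by the estimates of Mertens and Chebyshev. This proves \eqref{eq:growth}.
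\end{proof}

\end{document}
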